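\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Exponential mixing by fractional transport noise]{Exponential mixing of passive scalars transported by fractional Brownian motion with Hurst parameter in $(1/4,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

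\begin{document}

\begin{abstract}
We prove that a passive scalar on the torus is almost surely mixed at an exponential rate when it is transported by incompressible vector fields whose amplitudes are fractional noises. The result holds under a bracket condition for every Hurst parameter $H\in(1/4,1)$, and the rate does not depend on the diffusivity $\kappa$. It follows that the dissipation time has the order $\log(1/\kappa)$, and that strong fractional transport noise stabilizes semilinear heat equations.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long-time behavior of the advection--diffusion equation
\begin{equation}\label{eq}
du=(\kappa\Delta u-v_0\cdot\nabla u)\,dt-\sum_{k=1}^m v_k\cdot\nabla u\,dB^k,\qquad u(0)=u_0,
\end{equation}
on the torus $\TT^d$, $d\ge2$. Here $\kappa\ge0$, the vector fields $v_k$ are smooth and divergence free, $u_0$ has mean zero, and $B^1,\dots,B^m$ are independent fractional Brownian motions (fBm) with Hurst parameter $H\in(1/4,1)$. The question is whether the noise mixes exponentially, that is, whether the negative Sobolev norms of $u(t)$ decay almost surely at an exponential rate independent of $\kappa$.

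For random velocities with a Markov structure the answer is known in considerable generality. Dolgopyat, Kaloshin and Koralov \cite{DKK} proved exponential mixing for Brownian flows under H\"ormander conditions. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2} treated velocities solving stochastic fluid equations, with rates uniform in $\kappa$; see \cite{CR} for degenerate forcing. Gess and Yaroslavtsev \cite{GY} obtained uniform mixing and stabilization in the Kraichnan model, which corresponds to $H=1/2$. Compositions of independent random maps are studied in \cite{BCG,CIS,DD}. Most of these proofs apply Harris' theorem to the motion of two particles, with a Lyapunov function that is singular on the diagonal and is built from moment Lyapunov exponents.

For $H\neq1/2$ the two-point motion is not Markov. For $H>1/2$ moment Lyapunov exponents may be infinite, as the identity $\EE e^{B^1(t)}=e^{t^{2H}/2}$ shows. Fractional transport noise has been analyzed by Flandoli and Russo \cite{FR} for commuting fields, and numerically by Cifani and Flandoli \cite{CF}. The ergodic theory of equations driven by fBm \cite{H,DPT,LS}, like that for bounded mixing noises \cite{GK}, gives convergence in law to a stationary state. It does not give the decay of correlations along a single realization of the flow. To our knowledge, almost sure exponential mixing for \eqref{eq} has been open for every $H\ne1/2$.

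We prove it for all $H\in(1/4,1)$ and any drift $v_0$, under a bracket condition that holds, for instance, for four shear flows on $\TT^2$. More precisely, there is a deterministic $\gamma>0$ such that for each $\kappa\in[0,1]$ and all $u_0$
\[
\|u(t)\|_{H^{-1}}\le e^{-\gamma t}\|u_0\|_{H^1},\qquad \|u(t)\|_{L^2}\le\kappa^{-d/2}e^{-\gamma t}\|u_0\|_{L^2},\qquad t\ge\tau .
\]
The random time $\tau$ satisfies $\PP(\tau>t)\le C\exp(-ct^{\min\{1,2-2H\}})$ uniformly in $\kappa$ (Theorems \ref{main} and \ref{fbm}). The exponential decay and the resulting dissipation time $\log(1/\kappa)$ are optimal up to constants.

The stopping times in Section \ref{s5} are adapted from Duc, Garrido-Atienza, Neuenkirch and Schmalfu{\ss} \cite{DGNS}. They cut the time axis at stopping times between which the noise has a prescribed small norm, show that these times grow linearly, and multiply the resulting one-step estimates. In their work the contraction is supplied by a stable semigroup, and the noise is a perturbation. Here the noise itself has to contract, and this requires two steps. First, we split off from $B$ a sequence of independent Gaussian controls supported in short intervals, and condition on the remainder. Second, we study the two-point motion in $L^2$ of the Lebesgue measure. By incompressibility no interval can increase this norm, however large the noise is. On an interval where the remainder is small, the controls contract the norm strictly, by a Hardy inequality near the diagonal. It then suffices to count such intervals, which the stopping times do.

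Several ingredients have predecessors. The passage from two-point estimates to almost sure mixing is taken from \cite{DKK,BBP1}. Spectral gaps of averaged unitary operators were used for non-stationary matrix products by Virtser \cite{V} and Goldsheid \cite{G}. Weighted Poincar\'e inequalities for the Kraichnan model appear in \cite{LTZ,R}. Minorization by controllability is used as in \cite{S}, and our tail bound for the stopping times adapts the argument of Cass, Litterer and Lyons \cite{CLL}.

The paper is organized as follows. Section \ref{s2} contains the assumptions and the construction of the solution. Section \ref{s3} establishes the contraction on one interval. In Section \ref{s4} we prove exponential mixing under two conditions on the noise, and in Section \ref{s5} we verify them for fBm. Section \ref{s6} gives the lower bounds and shows that the noise stabilizes equations which are unstable without it.

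\section{Analytic preliminaries. Construction of the solution}\label{s2}

We equip $\TT^d=\RR^d/(2\pi\ZZ)^d$ with the normalized Lebesgue measure. Let $(V,\|\cdot\|,\langle\cdot,\cdot\rangle)$ be the space of real $L^2$ functions with mean zero, and $V_\alpha$ the Sobolev space with norm $\|(-\Delta)^{\alpha/2}\cdot\|$. We write $L(\cdot)$ for bounded operators and $L_2(V)$ for Hilbert--Schmidt operators. Our assumptions are the following.
\begin{itemize}
\item[{\bf(A1)}] $d\ge2$, $H\in(1/4,1)$, and $v_0,\dots,v_m$ are smooth and divergence free.
\item[{\bf(A2)}] Let $\mathfrak g$ be the linear span of the iterated Lie brackets of $v_1,\dots,v_m$ of length at least two, together with $v_1,\dots,v_m$ if $H\ge1/2$. For all $x\neq y$ in $\TT^d$ and $w\in\RR^d\setminus\{0\}$,
\[
\{(v(x),v(y)):v\in\mathfrak g\}=\RR^{2d},\qquad\{(v(x),Dv(x)w):v\in\mathfrak g\}=\RR^{2d}.
\]
\end{itemize}

\begin{example}\rm
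The shear fields $\sin x_j\,\partial_i$ and $\cos x_j\,\partial_i$, $i\ne j$, satisfy {\bf(A2)} for every $H$. For $d=2$ their complex span has the stream functions $e^{\mathrm{i}k\cdot x}$, $|k|=1$. The Poisson bracket of the modes $k$ and $l$ is a nonzero multiple of the mode $k+l$ unless $k$ and $l$ are parallel. Hence every $k\in\ZZ^2\setminus\{0\}$ is reached by brackets of length at least two. By density, fields in $\mathfrak g$ then take arbitrary values at two points, and have an arbitrary value and trace-free derivative at one point. For $d>2$ apply this in each coordinate plane.
\end{example}

With a view to rescaling, we consider for $(b,\kappa)\in[0,1]^2$ the equation and its characteristics
\begin{align}
du&=(\kappa\Delta u-b\,v_0\cdot\nabla u)\,dt-\sum_k v_k\cdot\nabla u\,dB^k,\label{eqb}\\
dX&=b\,v_0(X)\,dt+\sum_kv_k(X)\,dB^k+a\,dW,\qquad a=\sqrt{2\kappa}.\label{char}
\end{align}
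Here $B$ is a two-sided $\RR^m$-valued fBm, and $W$ is an independent Brownian motion in $\RR^d$. The symbol $\bE$ denotes expectation over $W$ only, while $\PP$ and $\EE$ refer to all other randomness. The constants $c,C>0$ may change from line to line and never depend on $(b,\kappa)$.

Put $p'=1$ if $H\ge1/2$ and $p'=(H+1/2)^{-1}$ otherwise. Fix a non-integer $p\in(\max\{2,1/H\},4)$ with $1/p+1/p'>1$. We write $\tn{\cdot}_{p,I}$ for the homogeneous $p$-variation norm on an interval $I$. Its $p$-th power is continuous and superadditive in $I$. We use four facts from rough path theory.
\begin{itemize}
\item[{\bf(R1)}] Along a fixed subsequence, the lifts of the dyadic piecewise linear interpolations of $(t,B,W)$ converge almost surely, in $p$-variation on compact intervals, to a geometric rough path $\bx(B)$ whose norm has all moments. The same limit is obtained in probability if only $B$ is interpolated \cite[Chapter 15]{FV}.
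\item[{\bf(R2)}] The translation $\cT_g$ of the $B$-components by a continuous path $g$ of finite $p'$-variation satisfies $\tn{\cT_g\bz}_{p,I}\le C(\tn{\bz}_{p,I}+\tn{g}_{p',I})$. Whenever the limit $\bx(B)$ exists, so does $\bx(B+g)$, and it equals $\cT_g\bx(B)$ \cite[Sections 9.4, 15.8]{FV}.
\item[{\bf(R3)}] An equation with smooth vector fields, bounded with all derivatives, that is driven by a geometric $p$-rough path $\bz$ generates a flow of diffeomorphisms. The flow and its inverse depend continuously on $\bz$ in every $C^k$ norm. Their derivatives are bounded in terms of $\tn{\bz}_p$ \cite[Section 11.2]{FV}.
\item[{\bf(R4)}] Cut $[0,1]$ successively into intervals on which the lift of $(B,W)$ has norm one, the last interval being possibly shorter. Their number $M$ satisfies $\PP\otimes\mathbf P(M>n)\le C\exp(-cn^{2/p'})$ \cite[Theorem 6.3]{CLL}.
\end{itemize}
Parameters such as $a$ and $b$ can be added to the state as constant components, so (R3) also covers the dependence on them.

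Let $\Phi[\bz]$ be the solution map of \eqref{char} driven by $\bz$, and put $\Phi_{s,t}=\Phi[\bx(B)|_{[s,t]}]$. These maps preserve volume, being limits of volume preserving maps. We define
\begin{equation}\label{S}
S_{s,t}f=\bE\big[f\circ\Phi_{s,t}^{-1}\big],\qquad f\in V .
\end{equation}
This is a strongly continuous family of contractions of $V$. We have $S_{r,t}S_{s,r}=S_{s,t}$, for dyadic times because $W$ has independent increments, and for all times by continuity. The next lemma identifies $u(t)=S_{0,t}u_0$ as the solution of \eqref{eqb} in the usual Wong--Zakai sense.

\begin{lemma}\label{nash}
Let $S^{(l)}$ be the solution operator of \eqref{eqb} with $B$ replaced by its $l$-th interpolation. Then $S^{(l)}_{s,t}f\to S_{s,t}f$ in $V$ in probability. If $\kappa>0$ and $s<t$, then almost surely
\[
\|S_{s,t}\|^2_{L_2(V)}\le C(\kappa(t-s))^{-d/2}.
\]
\end{lemma}
\begin{proof}
Formula \eqref{S} is classical for $S^{(l)}$. The convergence follows from (R1) and (R3) for continuous $f$, and then for all $f$ by density.

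The smoothed equation contracts $L^1$ and satisfies $\frac{d}{dt}\|u\|^2=-2\kappa\|\nabla u\|^2$. Nash's inequality $\|u\|^{1+2/d}\le C\|\nabla u\|\,\|u\|_{L^1}^{2/d}$ therefore gives $\|S^{(l)}_{s,t}f\|\le C(\kappa(t-s))^{-d/4}\|f\|_{L^1}$ for $f\in V$, with $C$ independent of the velocity. This bounds the $L^2$ norm of the kernel of $S^{(l)}_{s,t}$ on $V$, which is its Hilbert--Schmidt norm. The bound passes to the limit by Fatou's lemma.
\end{proof}

We close this section with a Gronwall-type estimate. Let $J(s,t)\ge1$ be the supremum, over $b\in[0,1]$ and $s\le s'\le t'\le t$, of the Lipschitz constants of $(x,a)\mapsto(\Phi_{s',t'}(x),a)$ and of its inverse on $\TT^d\times[0,\sqrt2]$. Put $J_n=\bE J(n,n+1)$.

\begin{lemma}\label{lip}
We have $\EE J_n=\EE J_0<\infty$, and $\|S_{n,t}\|_{L(V_{-1})}\le J_n$ for $t\in[n,n+1]$. There are a constant $\Lambda$ and a finite random variable $\Gamma$ such that $\bE J(0,t)\le\Gamma e^{\Lambda t}$ for all $t\ge0$.
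\end{lemma}
\begin{proof}
On each interval in (R4) the norm of $\bx(B)$ is bounded by a constant. Hence $J(0,1)\le C^M$ by (R3), and this is integrable because $p'<2$. The adjoint of $S_{n,t}$ is $g\mapsto\bE[g\circ\Phi_{n,t}]$, whose norm in $V_1$ is at most $J_n$. Finally, $J$ is submultiplicative and $W$ has independent increments, so $\bE J(0,n)\le J_0\cdots J_{n-1}$. The increments of fBm are mixing. Birkhoff's theorem thus gives the last claim with $\Lambda=1+\EE\log J_0$.
\end{proof}

\section{Contraction on an interval with small noise}\label{s3}

The aim of this section is to show that a random control produces a spectral gap for the two-point motion, provided that the rest of the driving signal is small. Denote by $L^2_0$ the space of mean-zero functions in $L^2(\TT^{2d})$. For $r_0\in(0,1/2]$ put $r_j=2^{-j}r_0$ and
\[
E_0=\{(x,y):|x-y|\ge r_0\},\qquad E_j=\{(x,y):r_j\le|x-y|<2r_j\},\quad j\ge1 .
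\]
For $j\geq1$ let $U_j$ be the uniform distribution on $E_{j-1}\cup E_j$.

\begin{lemma}\label{hardy}
Let $P$ be a Markov kernel on $\TT^{2d}$ that preserves the Lebesgue measure. Assume that $P(z,\cdot)\ge c_0U_j$ for all $j\ge1$ and $z\in E_j$, where $c_0>0$. Then $\|P\|_{L(L^2_0)}\le q$ for some $q<1$ depending only on $c_0$, $r_0$ and $d$.
\end{lemma}
\begin{proof}
Let $f\in L^2_0$. Let $m_j$ be the measure of $E_j$, and let $f_j$ and $\Var_jf$ be the mean and variance of $f$ on $E_j$. Invariance of the measure and the formula $\Var f=\min_\lambda\int(f-\lambda)^2$ give
\[
\|f\|^2-\|Pf\|^2=\int\Var_{P(z,\cdot)}f\,dz\ge c_0\sum_{j\ge1}m_j\Var_{U_j}f .
\]
The ratios $m_j/m_{j-1}$ are bounded above and below. By the law of total variance, the right hand side is therefore at least
\[
c\sum_{j\ge0}m_j\Var_jf+c\sum_{j\ge1}m_j(f_j-f_{j-1})^2 .
\]
For $j\ge1$ we have
\[
\sqrt{m_j}\,|f_j-f_0|\le\sum_{i=1}^j2^{-d(j-i)/2}\sqrt{m_i}\,|f_i-f_{i-1}| .
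\]
Young's convolution inequality yields the Hardy inequality $\sum_jm_j(f_j-f_0)^2\le C\sum_{j\geq1}m_j(f_j-f_{j-1})^2$. Altogether,
\[
\|f\|^2-\|Pf\|^2\ge c\sum_{j\geq0}m_j\big(\Var_jf+(f_j-f_0)^2\big)=c\|f-f_0\|^2\ge c\|f\|^2.\qedhere
\]
\end{proof}

Let $\mathcal M$ be $\TT^d\times\RR^d$ or $\TT^{2d}$, and let $\cK\subset\mathcal M$ be compact. We say that a $C^1$ map $\psi$ with values in $\mathcal M$ \emph{covers} $\cK$ if every point of $\cK$ has a preimage at which $D\psi$ is onto.

\begin{lemma}\label{cover}
Let $\mathcal F$ be a compact subset of $C^1_{\rm loc}(\RR^N;\mathcal M)$ whose elements cover $\cK$. Then there are a ball $O\subset\RR^N$ and $\eta>0$ with the following property. Every map $\psi$ within distance $\eta$ of $\mathcal F$ in $C^1(O)$ covers $\cK$, and the image under $\psi$ of the Lebesgue measure on $O$ dominates $\eta$ times the Lebesgue measure on $\cK$.
\end{lemma}
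\begin{proof}
Fix $(\psi_0,z)\in\mathcal F\times\cK$ and a regular preimage $\zeta^*$ of $z$. Split the coordinates as $\zeta=(\zeta',\zeta'')$ so that $\partial_{\zeta'}\psi_0(\zeta^*)$ is invertible. The contraction proof of the inverse function theorem provides a product of balls $O'\times O''$ around $\zeta^*$, a neighborhood $Y$ of $z$ and $\eta_0>0$ such that the following holds. If $\psi$ is within $2\eta_0$ of $\psi_0$ in $C^1(O'\times O'')$ and $\zeta''\in O''$, then $\psi(\cdot,\zeta'')$ is a diffeomorphism of $O'$ onto a set containing $Y$, with Jacobian at most $1/\eta_0$.

Changing variables in $\zeta'$ and integrating over $\zeta''$ proves both claims on $Y$, for all such $\psi$. Finitely many products of an $\eta_0$-neighborhood of $\psi_0$ with $Y$ cover $\mathcal F\times\cK$, and the lemma follows.
\end{proof}

For paths $h_1,\dots,h_N$ and $\zeta\in\RR^N$ we write $h_\zeta=\sum_i\zeta_ih_i$. In the next statement it matters that $\epsilon_0$ does not depend on $\varsigma$.

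\begin{proposition}\label{gap}
Assume {\bf(A1)} and {\bf(A2)}. There are $\epsilon_0>0$ and piecewise linear paths $h_1,\dots,h_N:[0,1]\to\RR^m$, with $h_i(0)=0$ and also $h_i(1)=0$ if $H<1/2$, such that for every $\varsigma>0$ there is $q\in(0,1)$ with the following property.

Let $(b,\kappa)\in[0,1]^2$, let $\zeta$ have the law $\mathcal N(0,\varsigma^2{\rm id})$, and let $\bz$ be an independent random geometric rough path such that $\tn{\bz}_{p,[0,1]}\le\epsilon_0$ with probability at least $1/2$. Put $\phi_\zeta=\Phi[\cT_{h_\zeta}\bz]$, and let $P((x,y),\cdot)$ be the law of $(\phi_\zeta(x),\phi_\zeta(y))$. Then $\|P\|_{L(L^2_0)}\le q$.
\end{proposition}
\begin{proof}
\emph{Step 1: controllability.} A word $(k_1,\dots,k_n)$ and a vector $t\in\RR^n$ determine the path that moves by $t_ie_{k_i}$, at constant speed, during $[(i-1)/n,i/n]$. If $H<1/2$ we keep only the paths that end at zero. For a given word these paths form a linear space. Choose a basis $h_1,\dots,h_N$, and let $\phi^0_\zeta$ be the map generated by $h_\zeta$ alone. It is a composition of flows of $v_1,\dots,v_m$. If the word is lengthened, the old family $\phi^0$ is the restriction of the new one to a linear subspace, so covering properties persist.

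We use the following form of the Chow--Rashevskii theorem \cite[Chapters 2, 3]{J}. Let complete vector fields $f_k$ on a connected manifold generate a Lie algebra that spans every tangent space. Then for any points $z,z'$ there is a word for which the map $t\mapsto e^{t_nf_{k_n}}\circ\dots\circ e^{t_1f_{k_1}}(z)$ takes the value $z'$ at a point where its derivative is onto.

We apply this on the connected manifolds
\[
\mathcal M_1=\TT^d\times(\RR^d\setminus\{0\}),\qquad\mathcal M_2=\TT^{2d}\setminus\{x=y\},
\]
with $f_k=(v_k(x),Dv_k(x)w)$ and $f_k=(v_k(x),v_k(y))$, respectively. If $H<1/2$, we apply it instead to the fields $(f_k,e_k)$ on $\mathcal M_i\times\RR^m$ and to the points $(z,0)$ and $(z',0)$. These fields are bracket generating by {\bf(A2)}. The restriction of the resulting map to the subspace $\sum_it_ie_{k_i}=0$ is then a submersion onto $\mathcal M_i$ at the point in question.

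By the implicit function theorem, a word that works for $(z,z')$ works for all nearby pairs. Concatenating finitely many words, we obtain for each compact $\cK\subset\mathcal M_i$ a word such that, for every $z\in\cK$, the image of $z$ under $\phi^0_\zeta$ covers $\cK$ as a function of $\zeta$.

\emph{Step 2: all scales near the diagonal.} For a smooth family $\phi=(\phi_\zeta)$ of maps of $\TT^d$ and $r\geq0$, define
\[
\psi^\phi_{r,x,w}(\zeta)=\Big(\phi_\zeta(x),\int_0^1D\phi_\zeta(x+\theta rw)\,w\,d\theta\Big).
\]
If this point is $(x',w')$, then $\phi_\zeta$ sends the pair $(x,x+rw)$ to $(x',x'+rw')$. Let $\cK_1=\TT^d\times\{1\le|w|\le4\}$. By Step 1 there is a word for which $\psi^{\phi^0}_{0,x,w}$ covers $\cK_1$ for all $(x,w)\in\cK_1$. By Lemma \ref{cover} and continuity in $r$, there is $r_0\in(0,1/2]$ such that the same is true of $\psi^{\phi^0}_{r,x,w}$ for all $r\in[0,r_0]$.

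Now put $\cK_2=E_0\cup E_1$. Lengthen the word so that, in addition, $\zeta\mapsto(\phi^0_\zeta(x),\phi^0_\zeta(y))$ covers $\cK_2$ for all $(x,y)\in\cK_2$. This fixes $h_1,\dots,h_N$. Apply Lemma \ref{cover} to the two resulting compact families, indexed by $[0,r_0]\times\cK_1$ and by $\cK_2$. We may take the same $O$ and $\eta$ for both.

\emph{Step 3: perturbation.} The map $(\zeta,x)\mapsto\Phi[\cT_{h_\zeta}\bz](x)$ is a component of the flow of an equation with state $(x,\zeta,a,b)$, driven by the Young pairing of $\bz$ with $(h_1,\dots,h_N)$. This pairing is continuous in $\bz$ \cite[Section 9.4]{FV}. By (R3), the map converges to $\phi^0$ in $C^2(O\times\TT^d)$ as $\tn{\bz}_p\to0$, uniformly in $(b,\kappa)$. Choose $\epsilon_0$ such that, for $\tn{\bz}_p\le\epsilon_0$, all maps in the two families change by at most $\eta$ in $C^1(O)$ when $\phi^0$ is replaced by $\phi$.

The density of $\zeta$ is bounded below on $O$. Fix $\bz$ with $\tn{\bz}_p\le\epsilon_0$. For $(x,y)\in E_1$, Lemma \ref{cover} shows that the law of $(\phi_\zeta(x),\phi_\zeta(y))$ dominates $cU_1$. For $(x,y)\in E_j$ with $j\ge2$, write $y=x+r_jw$ with $(x,w)\in\cK_1$. The law of $\psi^\phi_{r_j,x,w}(\zeta)$ dominates $c$ times the uniform distribution on $\cK_1$. The map $(x',w')\mapsto(x',x'+r_jw')$ carries that distribution to $U_j$. Averaging over $\bz$, we get $P((x,y),\cdot)\ge\frac c2U_j$ on $E_j$, with $c$ independent of $j$. Since every $\phi_\zeta$ preserves volume, Lemma \ref{hardy} applies.
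\end{proof}

\section{Exponential mixing}\label{s4}

\begin{definition}
Equation \eqref{eqb} is exponentially mixing with rate $\gamma>0$ if there is an almost surely finite random variable $D$ such that $\|u(t)\|_{V_{-1}}\le De^{-\gamma t}\|u_0\|_{V_1}$ for all $t\ge0$ and $u_0\in V_1$.
\end{definition}

Let $h_i$ and $\epsilon_0$ be given by Proposition \ref{gap}. Extend each $h_i$ continuously to $\RR$ by constants, and put
\[
\vartheta=\min\{1,2-2H\}.
\]
We need two properties of the noise.
\begin{itemize}
\item[{\bf(S1)}] There are a dyadic number $\delta=2^{-l}\le1/4$ and $\varsigma>0$ such that, on a suitable probability space,
\[
B=R+Z,\qquad Z(t)=\sum_{j\ge0}h_{\zeta^j}(t/\delta-j),
\]
where $\zeta^0,\zeta^1,\dots$ have the law $\mathcal N(0,\varsigma^2{\rm id})$ and $R,\zeta^0,\zeta^1,\dots$ are independent.
\item[{\bf(S2)}] Call $I_j=[j\delta,(j+1)\delta]$ \emph{quiet} if $\bE\tn{\bx(R)}^p_{p,I_j}\le\epsilon_0^p/2$. The number $G_n$ of quiet intervals in $[0,n]$ satisfies $\PP(G_n<n)\le C\exp(-cn^\vartheta)$.
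\end{itemize}
Note that $\bx(R)$ exists by (R2), and that $G_n$ is a function of $R$ alone. No independence between the pieces of $R$ is required.

\begin{theorem}\label{main}
Assume {\bf(A1)}, {\bf(A2)}, {\bf(S1)} and {\bf(S2)}. There are constants $\gamma,c,C>0$ such that for every $(b,\kappa)\in[0,1]^2$ there is a random time $\tau$ with $\PP(\tau>t)\le C\exp(-ct^\vartheta)$ and
\begin{align}
\|S_{0,t}\|_{L(V_1,V_{-1})}&\le e^{-\gamma t},\label{mix}\\
\|S_{0,t}\|_{L(V)}&\le\kappa^{-d/2}e^{-\gamma t}\qquad(\kappa>0),\label{diss}
\end{align}
for all $t\ge\tau$. In particular, \eqref{eqb} is exponentially mixing with rate $\gamma$ and $D=e^{\gamma\tau}$.
\end{theorem}
\begin{proof}
We condition on $R$. By (R2), the flow over $I_j$ is $\phi_j=\Phi[\cT_Z\bx(R)|_{I_j}]$. It depends only on $R$, on $\zeta^j$ and on the increments of $W$ in $I_j$. Hence the maps $\phi_j$ are conditionally independent. Let $P_j$ be the conditional two-point kernel of $\phi_j$. It preserves the Lebesgue measure, so it is a contraction of $L^2_0$. If $I_j$ is quiet, Markov's inequality shows that Proposition \ref{gap} applies after a linear change of time. Then $\|P_j\|_{L(L_0^2)}\le q$.

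Let $i<k$ and $f,g\in V$. Jensen's inequality gives
\[
\langle S_{i\delta,k\delta}f,g\rangle^2\le\bE\iint f(x)f(y)\,g(\Phi_{i\delta,k\delta}(x))\,g(\Phi_{i\delta,k\delta}(y))\,dx\,dy .
\]
Since $g\otimes g\in L^2_0$, we obtain
\[
\EE\big[\langle S_{i\delta,k\delta}f,g\rangle^2\,\big|\,R\big]\le\langle f\otimes f,P_i\cdots P_{k-1}(g\otimes g)\rangle\le q^{G}\|f\|^2\|g\|^2,
\]
where $G$ is the number of quiet intervals in $[i\delta,k\delta]$. For $Q,Q'\in L_2(V)$, take $f=Qe$ and $g=Q'^*e'$, and sum over $e,e'$ in an orthonormal basis. This yields
\begin{equation}\label{HS}
\EE\big[\|Q'S_{i\delta,k\delta}Q\|^2_{L_2(V)}\,\big|\,R\big]\le q^G\|Q\|^2_{L_2(V)}\|Q'\|^2_{L_2(V)} .
\end{equation}

Put $\gamma=\frac1{16d}\log(1/q)$. Choose first $Q=Q'=(-\Delta)^{-d/2}$. By \eqref{HS}, Markov's inequality and {\bf(S2)},
\[
\PP\big(\|S_{0,n}\|^2_{L(V_d,V_{-d})}>q^{n/2}\big)\le Cq^{n/2}+\PP(G_n<n)\le Ce^{-cn^\vartheta}.
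\]
Interpolating with $\|S_{0,n}\|_{L(V)}\le1$, we see that outside this event
\begin{equation}\label{e1}
\|S_{0,n}\|_{L(V_1,V_{-1})}\le q^{n/(4d)}=e^{-4\gamma n}.
\end{equation}
By Lemma \ref{lip}, with probability at least $1-Ce^{-\gamma n}$ we also have
\begin{equation}\label{e2}
\sup_{t\in[n,n+1]}\|S_{n,t}\|_{L(V_{-1})}\le e^{\gamma n}.
\end{equation}

If $\kappa>0$, choose next $Q=S_{0,\delta}$ and $Q'=S_{n-\delta,n}$. Given $R$, these operators are independent of $S_{\delta,n-\delta}$. Hence \eqref{HS} and Lemma \ref{nash} give
\[
\EE\big[\|S_{0,n}\|^2_{L_2(V)}\,\big|\,R\big]\le C\kappa^{-d}q^{G_n-2}.
\]
As before, with probability at least $1-Ce^{-cn^\vartheta}$,
\begin{equation}\label{e3}
\|S_{0,n}\|_{L(V)}\le\kappa^{-d/2}q^{n/4}\le\kappa^{-d/2}e^{-4\gamma n}.
\end{equation}

Let $\tau\ge1$ be the smallest integer such that \eqref{e1}--\eqref{e3} hold for all $n\ge\tau$. Summing the probabilities of failure gives the tail bound for $\tau$. For $t\in[n,n+1]$ with $n\ge\tau$ we have $t\le3n$, and \eqref{mix} and \eqref{diss} follow. For $t<\tau$ we use $\|S_{0,t}\|_{L(V_1,V_{-1})}\le1$.
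\end{proof}

\section{Stopping time analysis}\label{s5}

We now verify {\bf(S1)} and {\bf(S2)}. We define the stopping times from the average over $W$ of the norm of the noise, so that they depend on $B$ only. Put
\[
\chi_B(s,t)=\bE\tn{\bx(B)}^p_{p,[s,t]} .
\]
By (R1) and dominated convergence, $\chi_B$ is almost surely finite, continuous and superadditive. It vanishes on the diagonal, and it tends to infinity with $t$ because time is a component of $\bx(B)$. For $\mu>0$ define
\[
T_0=0,\qquad T_{i+1}=\inf\{t>T_i:\chi_B(T_i,t)\ge\mu\}.
\]
Then $\chi_B(T_i,T_{i+1})=\mu$, and by superadditivity the sequence has no finite accumulation point. Let $N_n$ be the number of stopping times in $(0,n]$. The next lemma is a quantitative counterpart of the linear growth proved in \cite{DGNS}.

\begin{lemma}\label{count}
For every $\mu>0$ there is $K\ge1$ such that $\PP(N_n>Kn)\le\exp(-n^\vartheta/2)$ for all integers $n\ge1$.
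\end{lemma}
\begin{proof}
Let $\mathcal A$ be the set of paths $B'$ such that $\bx(B')$ exists for almost every $W$ and
\[
\sum_{j<n}\chi_{B'}(j,j+1)\le2n\,\EE\chi_B(0,1).
\]
By stationarity and Markov's inequality, $\PP(\mathcal A)\ge1/2$. Let $\mathcal H$ be the Cameron--Martin space of $B$. By Borell's isoperimetric inequality \cite{Bo}, outside an event of probability at most $\exp(-n^\vartheta/2)$ we can write
\[
B=B'+g,\qquad B'\in\mathcal A,\qquad\|g\|_{\mathcal H}\le n^{\vartheta/2}.
\]

Among the $N_n$ intervals $I=[T_i,T_{i+1}]$ contained in $[0,n]$, at most $n$ have an integer in their interior. For each of the others, (R2) gives
\[
\mu\le C\big(\chi_{B'}(T_i,T_{i+1})+\tn{g}^p_{p',I}\big).
\]
Hence either $\chi_{B'}(T_i,T_{i+1})\ge c$ or $\tn{g}_{p',I}\ge c$. By superadditivity and the definition of $\mathcal A$, the first alternative occurs at most $Cn$ times. It remains to count the second.

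Let $H\ge1/2$. The increments of $B^k$ are nonnegatively correlated. Thus a sum, with arbitrary signs, of its increments over a partition of $[0,n]$ has variance at most $n^{2H}$. Since $g(t)=\EE[B(t)Y]$ for some $Y$ with $\|Y\|_{L^2}=\|g\|_{\mathcal H}$, it follows that
\[
\sum_I\tn{g}_{1,I}\le Cn^H\|g\|_{\mathcal H}\le Cn .
\]
Let $H<1/2$. Then $\|g\|^2_{\mathcal H}$ is a constant multiple of $[g]^2_\RR$, where
\[
[g]^2_I=\iint_{I^2}\frac{|g(t)-g(s)|^2}{|t-s|^{2+2H}}\,ds\,dt .
\]
The variation embedding \cite{FV2} states that $\tn{g}_{p',I}\le C|I|^H[g]_I$. Our intervals do not overlap and have length at most one, so
\[
\sum_I\tn{g}^2_{p',I}\le C\|g\|^2_{\mathcal H}\le Cn .
\]
In both cases the second alternative occurs at most $Cn$ times.
\end{proof}

\begin{lemma}\label{split}
For every $\delta>0$, the decomposition in {\bf(S1)} exists for all sufficiently small $\varsigma>0$.
\end{lemma}
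\begin{proof}
We show that the covariance of $Z$ is dominated by that of $B$. For a compactly supported $\RR^m$-valued step function $\varphi$,
\[
\EE\Big(\int\varphi\cdot dB\Big)^2=c_H\int|\hat\varphi(\xi)|^2|\xi|^{1-2H}d\xi .
\]
Fix $i$, let $g$ be the derivative of $h_i(\cdot/\delta)$, and put $\xi_l=\xi+2\pi l/\delta$. Parseval's identity for Fourier series and the Cauchy--Schwarz inequality give
\begin{align*}
\sum_{j\in\ZZ}\Big(\int\varphi(t)\cdot g(t-j\delta)\,dt\Big)^2&=C\int_0^{2\pi/\delta}\Big|\sum_{l\in\ZZ}\hat\varphi(\xi_l)\cdot\overline{\hat g(\xi_l)}\Big|^2d\xi\\
&\le C\Big(\sup_\xi\sum_{l\in\ZZ}|\hat g(\xi_l)|^2|\xi_l|^{2H-1}\Big)\int|\hat\varphi(\xi)|^2|\xi|^{1-2H}d\xi .
\end{align*}
Since $g$ is a step function, $|\hat g(\xi)|\le C\min\{1,|\xi|^{-1}\}$. If $H<1/2$, then $\int g=0$, so also $|\hat g(\xi)|\le C|\xi|$. As $H<1$, the supremum is finite in both cases.

Summing over $i$, we find $\EE(\int\varphi\cdot dZ)^2\le C\varsigma^2\,\EE(\int\varphi\cdot dB)^2$. For small $\varsigma$ the difference of the covariances of $B$ and $Z$ is therefore positive semidefinite. Let $R$ be a centered Gaussian process with this covariance, independent of the $\zeta^j$. It has a continuous version by Kolmogorov's criterion, and $R+Z$ is an fBm.
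\end{proof}

\begin{theorem}\label{fbm}
Under {\bf(A1)} and {\bf(A2)}, fractional Brownian motion satisfies {\bf(S1)} and {\bf(S2)}. Hence the conclusions of Theorem \ref{main} hold for every $H\in(1/4,1)$.
\end{theorem}
\begin{proof}
The total variation of $Z$ on $I_j$ is at most $C|\zeta^j|$. By (R2) there is thus a constant $C_1$, independent of $\delta$ and $\varsigma$, such that
\[
\bE\tn{\bx(R)}^p_{p,I_j}\le C_1\big(\chi_B(j\delta,(j+1)\delta)+|\zeta^j|^p\big).
\]
We choose the parameters in the following order. Put $\mu=\epsilon_0^p/(4C_1)$, and take $K$ from Lemma \ref{count}. Choose $\delta=2^{-l}\le1/(4K)$. Finally choose $\varsigma$ so small that Lemma \ref{split} applies and $\PP(|\zeta^0|^p>\mu)\le1/8$. This gives {\bf(S1)}.

If the interior of $I_j$ contains no stopping time, then $\chi_B(j\delta,(j+1)\delta)\le\mu$. If also $|\zeta^j|^p\le\mu$, then $I_j$ is quiet. Consider the $n/\delta$ intervals $I_j\subset[0,n]$. By Lemma \ref{count}, outside an event of probability $\exp(-n^\vartheta/2)$, at most $Kn\le n/(4\delta)$ of them violate the first condition. By Hoeffding's inequality, outside an event of probability $e^{-cn}$, at most $n/(4\delta)$ violate the second. Off these two events $G_n\ge n/(2\delta)\ge n$, which is {\bf(S2)}.
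\end{proof}

\begin{remark}\rm
The time $\tau$ depends on $\kappa$, although its tail bound does not. For $H>1/2$ we do not know whether the exponent $2-2H$ in that bound is optimal. The almost sure decay is exponential for every $H$.
\end{remark}

\section{Comparison with the deterministic equation}\label{s6}

Without noise and drift, \eqref{eq} is the heat equation. Its dissipation time
\[
t_{\rm dis}(\kappa)=\inf\{t\geq0:\|S_{0,t}\|_{L(V)}\le1/2\}
\]
is then of order $1/\kappa$. We first determine this time in the presence of the noise, and show that mixing cannot be faster than exponential.

\begin{theorem}\label{lower}
Assume {\bf(A1)} and {\bf(A2)}, and let $\Gamma,\Lambda$ be as in Lemma \ref{lip}. If $\kappa=0$ and $u_0\in V_1\setminus\{0\}$, then
\[
\|u(t)\|_{V_{-1}}\ge\Gamma^{-1}e^{-\Lambda t}\,\|u_0\|^2/\|u_0\|_{V_1},\qquad t\geq0 .
\]
Moreover, $c\log(1/\kappa)\le t_{\rm dis}(\kappa)\le C\log(1/\kappa)$ with probability tending to one as $\kappa\to0$.
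\end{theorem}
\begin{proof}
For $\kappa=0$ the flow does not depend on $W$. Hence $\|u(t)\|=\|u_0\|$ and $\|u(t)\|_{V_1}\le\Gamma e^{\Lambda t}\|u_0\|_{V_1}$. The first claim follows from $\|u\|^2\le\|u\|_{V_1}\|u\|_{V_{-1}}$.

The upper bound on $t_{\rm dis}$ follows from \eqref{diss}. For the lower bound take $u_0=\sqrt2\sin x_1$. The inverse flows with $a=\sqrt{2\kappa}$ and $a=0$ differ by at most $aJ(0,t)$. By \eqref{S}, the corresponding solutions differ by at most $2\sqrt\kappa\,\Gamma e^{\Lambda t}$. The solution with $a=0$ has norm one, so $\|S_{0,t}\|_{L(V)}\ge1-2\sqrt\kappa\,\Gamma e^{\Lambda t}$.
\end{proof}

Finally, let $F:V\to V$ have Lipschitz constant $c_F$ and satisfy $F(0)=0$. Consider
\begin{equation}\label{semi}
du=(\Delta u-v_0\cdot\nabla u+F(u))\,dt-\sigma\sum_kv_k\cdot\nabla u\,dB^k .
\end{equation}
We interpret it in the mild form $u(t)=S_{0,t}u_0+\int_0^tS_{r,t}F(u(r))\,dr$, where $S$ now solves the linear part of \eqref{semi}. Picard iteration gives a unique global solution. For $\sigma=0$ and $v_0=0$, the trivial solution is exponentially stable if $c_F<1$, and it is unstable for $F(u)=c_Fu$ with $c_F>1$. The result of \cite{DGNS} preserves deterministic stability under a small fractional noise. The next theorem shows that a large transport noise creates stability for any $c_F$. For white noise, stabilization of this kind goes back to \cite{ACW}; see also \cite{GY}.

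\begin{theorem}\label{stab}
Assume {\bf(A1)} and {\bf(A2)}. There is $c_*>0$ with the following property. If $\sigma\ge2$ and
\[
c_F\le\rho:=c_*\,\sigma^{1/H}/\log\sigma,
\]
then there is an almost surely finite $D$ such that every solution of \eqref{semi} satisfies $\|u(t)\|\le De^{-\rho t}\|u_0\|$ for all $t\ge0$.
\end{theorem}
\begin{proof}
Put $\lambda=\sigma^{1/H}$ and use $\lambda t$ as the new time. By self-similarity of fBm, the linear part of \eqref{semi} becomes \eqref{eqb} with $b=\kappa=1/\lambda$. The Lipschitz constant becomes $c_F/\lambda$. By \eqref{diss} there is an integer $n\le C_2\log\sigma$, with $C_2$ independent of $\sigma$, such that $\|S_{0,n}\|_{L(V)}\le1/8$ with probability at least $3/4$. Take $c_*=1/(10C_2)$, so that $nc_F/\lambda\le1/10$.

The operators $S_{r,t}$ are contractions. Gronwall's lemma therefore gives $\|u(t)\|\le e^{c_F(t-s)/\lambda}\|u(s)\|$ for $s\le t$. Inserting this into the mild form, we obtain
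\[
\|u((k+1)n)\|\le\xi_k\|u(kn)\|,\qquad\xi_k=\|S_{kn,(k+1)n}\|_{L(V)}+e^{1/10}-1 .
\]
The sequence $(\xi_k)$ is stationary and ergodic. It is bounded by $9/8$, and $\xi_0\le1/4$ with probability at least $3/4$. Hence
\[
\EE\log\xi_0\le\tfrac34\log\tfrac14+\tfrac14\log\tfrac98<-1 .
\]
By Birkhoff's theorem, $\xi_0\cdots\xi_{k-1}\le D'e^{-k}$ for all $k$, with a finite random variable $D'$. Between consecutive multiples of $n$ the norm grows by a factor of at most $e^{1/10}$. In the original time the decay rate is therefore at least $\lambda/n\ge\rho$.
\end{proof}

\end{document}
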